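\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\sG}{\mathsf G}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\res}{\operatorname{res}}
\begin{document}
\title{A Four-Level TQFT of Hodge Integrals on Covers of a Curve, and its Bethe Ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cavalieri organized the integrals that a rank two bundle defines on spaces of admissible covers into a weighted TQFT, and diagonalized it for the torus of determinant one. We extend the theory to rank four and diagonalize it, again for the torus of determinant one, in every degree, genus and level, and with arbitrary stationary descendants. The representations of $S_d$ are replaced by solutions of Bethe equations, and descendants become constant terms of powers of a difference operator. The rank two theory, with both of its weights free, is a limit of this one.
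\end{abstract}

\section*{Introduction}

Let $C$ be a smooth projective curve of genus $g$, and let $N$ be a sum of line bundles on $C$, scaled by a torus. Integrating the Euler class of $-R^\bullet\pi_*f^*N$ over degree $d$ covers of $C$ gives a deformation of Hurwitz numbers. In rank two, Cavalieri \cite{C} showed that the integrals over admissible covers form a semisimple two-level weighted TQFT $\mathcal U$. He identified $\mathcal U$ with a normalization of the stable map theory of Bryan and Pandharipande \cite{BP}, and gave a closed formula at every level when the weights satisfy $s_1+s_2=0$. For other weights, rank two is now described by Bethe roots, through stable pairs and the work of Schimpf \cite{Schi}.

Rank four, with weights adding up to zero, is the setting of the refined Gromov--Witten theory of Brini and Schuler \cite{BS}. They conjecture a match with $K$-theoretic stable pairs, studied for local curves by Monavari \cite{Mo}, and they evaluate the resolved conifold for special weights. Other special weights are treated in \cite{Schu}. For general weights there are conjectures in \cite{GPS,HS}; in \cite{GPS} the degree one case is tied to a conjectural evaluation of Hodge integrals. These works concern the Calabi--Yau level $\deg N=2g-2$. Here we treat all degrees and all levels, with descendants.

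Let $N=L_1\oplus\dots\oplus L_4$ have level $k=(\deg L_1,\dots,\deg L_4)$ and weights $s_1,\dots,s_4$, and put $\sigma=s_1s_2s_3s_4$. For partitions $\underline\eta$ of $d$, prescribed as ramification profiles over fixed points of $C$, define
$$
Z_d(g|k)_{\underline\eta}=\sum_h u^{2h-2}\int_{[\overline M^\bullet_h(C,\underline\eta)]^{vir}}e^{eq}(-R^\bullet\pi_*f^*N).
$$
We integrate over relative stable maps. In rank two this differs from integrating over admissible covers by an explicit scalar (Section \ref{special}). We also allow insertions $\tau_m=\psi^m\mathrm{ev}^*[p]$, where $p\in C$, and collect them in
$$
\sG(\xi)=1+u^2\sigma\sum_{m\ge0}\xi^{m+2}\tau_m .
$$

\begin{theorem}\label{tqft}
The series $Z_d(g|k)_{\underline\eta}$ are the structure coefficients of a semisimple four-level weighted TQFT $\mathcal V$.
\end{theorem}

This is proved as in rank two. Let $\cA_d$ be the level zero Frobenius algebra, $\lambda\in\cA_d$ the genus adding element, and $\mu_i\in\cA_d$ the element that lowers $k_i$ by one. A subscript $\rho$ denotes the eigenvalue on an idempotent $\rho$. The real problem is to find these eigenvalues.

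Assume $s_1+s_2+s_3+s_4=0$. Put $q_i=e^{us_i}$, $q=q_3q_4$, $q_5=1/q$ and $[x]=x^{1/2}-x^{-1/2}$. The \emph{Bethe equations} for $X=(X_1,\dots,X_d)$ are
\begin{equation}\label{bethe}
P_a:=q_2\,\frac{qX_a-1}{X_a-1}\prod_{b\ne a}\prod_{i=3}^5\frac{q_iX_a-X_b}{X_a-q_iX_b}=1,\qquad a=1,\dots,d.
\end{equation}
A solution is \emph{regular} if $X_a\ne0,1,q_5$, and $X_a/X_b\ne1,q_3,q_4,q_5$ for $a\neq b$. Solutions are taken up to order. Set
$$
\Pi(c)=\prod_{a,b}[cX_a/X_b],\qquad \Pi'=\prod_{a\ne b}[X_a/X_b],\qquad H=\det\Big(-\frac{\partial\log P_a}{\partial\log X_b}\Big),
$$
$$
M_0=H\,\frac{\Pi(q_3)\Pi(q_4)}{\Pi'\,\Pi(q)}\prod_a(1-X_a)(qX_a-1),\qquad M_2=\prod_a(-q^{1/2}X_a),
$$
$$
M_j=\frac{\Pi(q_j)}{\Pi(q)}\prod_a q_2^{1/2}(qX_a-1)\qquad(j=3,4).
$$

\begin{theorem}\label{main}
If $\sum s_i=0$, the idempotents of $\cA_d$ correspond bijectively to the regular solutions of \eqref{bethe}, in such a way that $\lambda=M_0\mu_1^2$ and $\mu_j=M_j\mu_1$ for $j=2,3,4$. Hence
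$$
Z_d(g|k)=\sum_\rho\mu_{1,\rho}^{\,2g-2-\deg N}\,M_0^{g-1}M_2^{-k_2}M_3^{-k_3}M_4^{-k_4}.
$$
Each insertion $\tau_m$ multiplies the summand by $\tau_{m,\rho}$.
\end{theorem}

At the Calabi--Yau level $\mu_1$ drops out, and $Z_d(g|k)$ is an explicit rational function of the $q_i^{1/2}$. The next theorem supplies the descendants and the other levels. Let $S$ be the shift $f(x)\mapsto f(e^ux)$, and attach to a solution $X$ the operator
\begin{equation}\label{lax}
\begin{gathered}
L=S^{-s_1-s_2}-x^{-s_1/(s_1+s_2)}\,U(x)\,S^{s_3},\\
U(x)=(1-x)\prod_a\frac{(1-q_3xX_a)(1-q_4xX_a)}{(1-xX_a)(1-qxX_a)}.
\end{gathered}
\end{equation}
Write $\res$ for the coefficient of $S^0$, and $\mathrm{CT}$ for the coefficient of $x^0S^0$ in the expansion at $x=0$.

\begin{theorem}\label{desc}
Let $\rho$ correspond to $X$. Specialize $s_1,s_2,s_3$ to positive integers with sum $n=-s_4$. Then
\begin{equation}\label{walk}
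\sG_\rho(1)=(-1)^{s_2}\,\frac{s_1!\,s_2!\,s_3!}{n!}\ \mathrm{CT}\,L^n .
\end{equation}
These values determine all $\tau_{m,\rho}$, for all weights with $\sum s_i=0$, by interpolation. With $\varnothing$ the idempotent of degree zero and $B_m$ the Bernoulli numbers ($B_1=-\frac12$),
\begin{equation}\label{grr}
\log\frac{\mu_{i,\rho}}{s_i^d}=-\sum_{m\ge1}\frac{B_m}{m(-s_i)^m}\Big(\tau_m+\frac{u^2\sigma}2\sum_{a+b=m-2}(-1)^a\tau_a\tau_b\Big)\Big|^\rho_\varnothing .
\end{equation}
\end{theorem}

The anti-diagonal theory of \cite{C} is the locus $s_1+s_2=0$, and all of $\mathcal U$ is the limit $s_3\to\infty$. Two things are not done here. We do not solve $\mathcal V$ when $\sum s_i\ne0$. Also, the theorems determine $\mathcal V$ up to isomorphism, but do not express its idempotents in the basis of ramification profiles.

The proof attaches a $(-1,-1)$-curve to $C$ and sums over its covers. The result is a tau function of triple Hodge integrals, so it satisfies a bilinear equation (Section \ref{triple}). After division by its degree zero part it is a polynomial (Section \ref{conifold}). The two facts force the roots of this polynomial to solve \eqref{bethe}. Section \ref{betheeq} studies the equations, and Section \ref{compute} completes the computation.

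Several ideas come from elsewhere. The equations \eqref{bethe} are those of quantum toroidal $\mathfrak{gl}_1$ \cite{FJMM} and of the quantum $K$-theory of the Hilbert scheme \cite{AO}. Sums of the shape of Theorem \ref{main} occur in gauge theory \cite{NS}. The passage from bilinear to Bethe equations is as in \cite{KLWZ}. The integrability of triple Hodge integrals is developed in \cite{LYZZ,Ta}. Proposition \ref{gap} is a form of the conifold gap of \cite{HK}, whose leading term for local $\mathbb P^2$ is proved in \cite{BS}.

\section{Construction of the Theory}\label{construction}

In this section the weights are arbitrary. Domains may be disconnected, and a contracted connected component is allowed only if it carries an insertion. We put $\Lambda(s)=\sum(-1)^ic_i(\mathbb E)s^{h-i}$ and use the unstable conventions
$$
\int_{\overline M_{0,1}}\frac1{1-\xi\psi}=\frac1{\xi^2},\qquad\int_{\overline M_{0,2}}\frac1{(1-\xi\psi_1)(1-\xi'\psi_2)}=\frac1{\xi+\xi'}.
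$$
Thus $\sG(\xi)$ is $u^2\sigma\xi^2$ times the insertion $\mathrm{ev}^*[p]/(1-\xi\psi)$.

\subsection{Proof of Theorem \ref{tqft}}
The degeneration formula \cite{Li} and the normalization sequence give the gluing laws as in \cite{BP,C}. Each node contributes $u^2\sigma$, so indices are raised by $\mathfrak z(\eta)(u^2\sigma)^{\ell(\eta)}$, where $\mathfrak z(\eta)$ is the order of the centralizer.

Multiply an invariant with $r$ relative points by $(u\sqrt\sigma)^{d(2-2g-r)+\sum\ell(\eta_i)}$. The exponent of $u$ becomes the virtual dimension, and the constant term becomes $\prod s_i^{-dk_i}$ times a Hurwitz number. The level zero tube is an idempotent congruent to the identity modulo $u$, so it is the identity. The rescaled algebra is a deformation of the class algebra of $S_d$ over $\mathbb Q[s_i^{\pm1},\sqrt\sigma][[u]]$, and the $p(d)$ idempotents lift. \qed

\medskip
A cap with one insertion defines $\tau_m\in\cA_d$. By degeneration, several insertions act as the product of these elements. The divisor equation and a dimension count give
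\begin{equation}\label{order}
\tau_{0,\rho}=d-\tfrac1{24},\qquad\tau_{m,\rho}=O(u^m).
\end{equation}
So the coefficient of $u^j$ in $\sG_\rho(\xi)$ lies in $\mathbb Q[s_i^{\pm1},\sqrt\sigma,\xi]$. It is homogeneous of degree $j$ if $\deg\xi=-1$. Positive integer triples are Zariski dense, which proves the interpolation claim in Theorem \ref{desc}.

\subsection{The Level Operators}

\begin{lemma}\label{level}
Formula \eqref{grr} holds, and the form $\sum_i\log\mu_{i,\rho}\,ds_i$ is closed.
\end{lemma}

\begin{proof}
Let $K=R^\bullet\pi_*f^*[\mathcal O_p]$, of rank $d$ and weight $s_i$. For every integer $n$, the element $\mu_i^n$ is the insertion of $e^{eq}(K)^n$. After division by $s_i^{dn}$, both are polynomial in $n$ at each order in $u$. Hence $\log(\mu_i/s_i^d)$ is the insertion of $-\sum_{m\geq1}(m-1)!(-s_i)^{-m}\mathrm{ch}_m(K)$. By Grothendieck--Riemann--Roch, as in \cite{FP},
$$
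\mathrm{ch}_m(K)=\frac{B_m}{m!}\Big(\pi_*(\psi^m\mathrm{ev}^*[p])+\frac12\iota_*\sum_{a+b=m-2}(-1)^a\psi^a\psi'^{\,b}\,\mathrm{ev}^*[p]\Big),
$$
where $\iota$ glues two markings. Gluing contributes $u^2\sigma$. The terms in which all new markings lie on contracted components must be removed. This gives \eqref{grr}.

Now rotate the tube with weight $z$. Let $T_i(s)=\mu_i+O(z)$ be the operator of the tube with $k_i=-1$ and fibre weights $s$ over $0$. Degenerating the tube with $k_i=k_j=-1$ in two ways gives
$$
T_i(s)\,T_j(s)|_{s_i\to s_i+z}=T_j(s)\,T_i(s)|_{s_j\to s_j+z}.
$$
The diagonal entries of the coefficient of $z$, in the basis of idempotents, give $\mu_{i,\rho}\partial_{s_i}\mu_{j,\rho}=\mu_{j,\rho}\partial_{s_j}\mu_{i,\rho}$.
\end{proof}

\section{Triple Hodge Integrals}\label{triple}

Put $\kappa=-s_3-s_4$ and $v=us_1$. For a series $\mathbf t(\psi)$ let
$$
\cF_h(\mathbf t)=\sum_{2h-2+n>0}\frac1{n!}\int_{\overline M_{h,n}}\frac{\Lambda(\kappa)\Lambda(s_3)\Lambda(s_4)}{\kappa s_3s_4}\prod_i\mathbf t(\psi_i),\qquad\cF=\sum_h(-v^2)^{h-1}\cF_h .
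$$
Given variables $a_\xi$, define $\log\cT(x)$ by the same sum, taken over all $n\ge1$ with the unstable terms included, at
$$
\mathbf t=\sum_\xi(q^{-1/2}x)^{-s_1\xi}\frac{a_\xi}{1-\xi\psi}.
$$
Put $\gamma_j=-\frac{vs_3s_4}{\kappa}\binom{js_4/\kappa+j-1}{j-1}$. Let $\mathsf s_\nu$ be the Schur function and $c(\nu)$ the sum of the contents of $\nu$.

\begin{fact}[Mari\~no--Vafa formula, \cite{LLZ,OP}]\label{MV}
If $a_{j/\kappa}=\gamma_jp_j$ for $j\ge1$, where the $p_j$ are power sums, and the other $a_\xi$ vanish, then
$$
\cT(x)=\sum_\nu(q^{-1/2}x)^{-s_1|\nu|/\kappa}\,q_1^{c(\nu)s_4/\kappa}\,\mathsf s_\nu(p)\,\mathsf s_\nu(q_1^{-1/2},q_1^{-3/2},\dots).
$$
\end{fact}

\subsection{The Bilinear Equation}
Let $\cT^w$ be $\cT$ with $\gamma_jw^j$ added to each $a_{j/\kappa}$, and put
$$
\Phi=\frac{\cT^w}{\cT},\qquad U(x)=\frac{\cT(q_3x)\cT(q_4x)}{\cT(x)\cT(qx)},\qquad L=S^{-\kappa}-x^{-s_1/\kappa}U(x)S^{s_3}.
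$$
In Section \ref{compute} these will become the $U$ and $L$ of \eqref{lax}.

\begin{prop}\label{hirota}
For arbitrary indices $\xi$ at which the unstable terms are defined,
\begin{equation}\label{three}
\Phi(qx)-\Phi(x)=w\,x^{-s_1/\kappa}\,U(x)\,\Phi(q_3x).
\end{equation}
If $\kappa$ and $s_3$ are positive integers, then also
\begin{equation}\label{resL}
\res L^{\kappa+s_3}=\kappa\gamma_\kappa\,\frac{\partial}{\partial a_1}\log\frac{\cT(x)}{\cT(q_4x)}.
\end{equation}
\end{prop}

\begin{proof}
Up to a power of $x$, the coefficient of $a_{\xi_1}\cdots a_{\xi_n}$ in either identity is rational in the $\xi_i$ at each order in $u$ and $w$. So we may assume $\kappa\xi_i\in\mathbb Z_{>0}$ and use Fact \ref{MV}.

The series $\mathsf T_n(p,\bar p)=\sum_\nu(YW^n)^{|\nu|}W^{c(\nu)}\mathsf s_\nu(p)\mathsf s_\nu(\bar p)$ form, up to constants, a 2D Toda tau function \cite{OS}. Its Fay identity reads
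$$
\mathsf T_0(p+w,\bar p+b)\mathsf T_0(p,\bar p)-\mathsf T_0(p+w,\bar p)\mathsf T_0(p,\bar p+b)=Ywb\,\mathsf T_1(p+w,\bar p+b)\mathsf T_{-1}(p,\bar p),
$$
where $+w$ adjoins the variable $w$ to the alphabet. Take $Y=q_1^{1/2}x^{-s_1/\kappa}$, $W=q_1^{s_4/\kappa}$, $b=q_1^{-1/2}$, and for $\bar p$ the alphabet $q_1^{-3/2},q_1^{-5/2},\dots$. Then $\mathsf T_n(p,\bar p)=\cT(q_4^{-n}x)$ and $\mathsf T_n(p,\bar p+b)=\cT(qq_4^{-n}x)$. This proves \eqref{three}.

The lattice shift is $D=S^{-s_4}$. Write $\Phi=\sum\Phi_nw^n$ and $\mathbf W=\sum\Phi_nD^n$. Then \eqref{three} says $L=\mathbf WS^{-\kappa}\mathbf W^{-1}$, so $L^{\kappa+s_3}=\mathbf WD^{-\kappa}\mathbf W^{-1}$. Now \eqref{resL} is the case $j=\kappa$ of the Toda formula $\res(\mathbf WD^{-j}\mathbf W^{-1})=j\partial_{p_j}\log(\mathsf T_0/\mathsf T_{-1})$; see \cite{UT}.
\end{proof}

\subsection{A Vanishing Result}
Let $\phi_j=(1-j\psi/\kappa)^{-1}$, and let $\partial_j$ be the derivative in the direction $\phi_j$. Put $\mathbf t_*=\psi+\kappa(1-\phi_1)$, which is $O(\psi^2)$. Define $\beta_h$ by $\sum\beta_hu^{2h-2}=1/([q_3][q_4])$.

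\begin{lemma}\label{local}
If $m\ge1$, all $j_i\ge1$, and $\sum j_i<2h-2+m$, then $\partial_{j_1}\cdots\partial_{j_m}\cF_h(\mathbf t_*)=0$. For $h\ge2$ we have $(-\kappa^2)^{h-1}\cF_h(\mathbf t_*)=(2h-3)!\,\beta_h$.
\end{lemma}

\begin{proof}
Let $\mathbf t=\sum a_\xi/(1-\xi\psi)$ and $\delta=-s_1\log(q^{-1/2}x)$. By the string equation,
$$
\log\cT(x)=\cF(\mathbf t+\delta)-\cF(\delta)-\frac{\delta\sum a_\xi/\xi}{v^2\kappa s_3s_4}+(\text{terms independent of }\delta).
$$
Here $\cF(\delta)$ is a constant plus an odd function. The coefficient of $w$ in \eqref{three} at $x=1$ therefore reads
$$
1+\gamma_1\big(\partial_1\cF(\mathbf t+\tfrac{v\kappa}2)-\partial_1\cF(\mathbf t-\tfrac{v\kappa}2)\big)=e^{\Delta\cF},\qquad\Delta=-4\sinh\tfrac{vs_3\partial_0}2\,\sinh\tfrac{vs_4\partial_0}2 .
$$
Its coefficients are polynomial in the $\xi$, so it holds for all $\mathbf t$.

Take $\mathbf t=\psi+\kappa(r-\phi_1)+\sum_{j\ge1}\theta_j\phi_j$, with $r-1$ and the $\theta_j$ formal, and put $E=\sum j\theta_j\partial_j$. The string equation gives $\kappa\partial_1\cF=E\cF-\mathbf t(0)^2/(2v^2s_3s_4)+\text{const}$. Hence
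\begin{equation}\label{ode}
r+\frac1\kappa\sum\theta_j+\frac{\gamma_1}\kappa\big(E\cF|_{r+v/2}-E\cF|_{r-v/2}\big)=e^{\Delta\cF}.
\end{equation}
Let $F(r)=\partial_{j_1}\cdots\partial_{j_m}\cF_h|_{\theta=0}$ and $J=\sum j_i$. By the string and dilaton equations, $F=F(1)\,r^{J-(2h-2+m)}$ if $2h-2+m>0$, and $F$ is a polynomial if $h=0$ and $m=1,2$.

At $\theta=0$, \eqref{ode} says $\Delta\cF=\log r$. This gives the second claim. For the first, we show by induction on $m\geq1$, and then on $h$, that $F$ is a polynomial. Apply $\partial_{j_1}\cdots\partial_{j_m}$ to \eqref{ode}, set $\theta=0$, and take the coefficient of $v^{2h}$. By induction $rF''-JF'$ is a polynomial. This operator sends $r^a$ to $a(a-1-J)r^{a-1}$, so $F$ cannot be a nonzero multiple of a negative power of $r$.
\end{proof}

\section{The Conifold}\label{conifold}

Let $Y$ be the total space of $\mathcal O(-1)^{\oplus2}$ over $\mathbb P^1$, with its full torus action. Its toric divisors have classes
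$$
\ell_1=y+b_1,\qquad\ell_2=y+b_2,\qquad\ell_3=b_3-y,\qquad\ell_4=b_4-y.
$$
We consider $Y\times\mathbb C^2$, where $\mathbb C^2$ has weights $s_3,s_4$ and $\sum b_i=\kappa$. The weights are otherwise generic, and $Q$ records the degree. A \emph{leg of degree} $n\ge1$ is an insertion $\mathrm{ev}^*[p]/(\omega/n-\psi)$, where $p$ is a fixed point and $\omega$ is one of the normal weights $\ell_3(p),\ell_4(p)$.

\begin{prop}\label{gap}
The connected series of $Y\times\mathbb C^2$ with legs of total degree $n\ge1$ is a polynomial in $Q$ of degree at most $n$. The connected series without insertions, in positive degrees, is $\sum_{n\ge1}Q^n/(n[q_3^n][q_4^n])$.
\end{prop}

\begin{proof}
\emph{Step 1: ancestors.} Define $\mathsf S(\zeta)$ by $(\mathsf S(\zeta)f,f')=(f,f')+\langle\frac f{\zeta-\psi},f'\rangle_0$. By the mirror theorem \cite{G1},
$$
(\mathsf S(\zeta)[p],y^i)=\sum_{d\ge0}Q^d(y+d\zeta)^i\,\frac{\prod_{m=0}^{d-1}(\ell_3-m\zeta)(\ell_4-m\zeta)}{\prod_{m=1}^d(\ell_1+m\zeta)(\ell_2+m\zeta)}\bigg|_p\qquad(i=0,1).
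$$
So $\mathsf S(\omega/n)[p]$ is a polynomial in $Q$ of degree at most $n$. This settles genus zero with one or two legs, where the series are $\zeta(\mathsf S(\zeta)[p],1)$ and $(\mathsf S(\zeta)[p],\mathsf S(\zeta')[p'])/(\zeta+\zeta')$ up to constants. In the stable range, $[p]/(\zeta-\psi)$ may be replaced by the ancestor insertion $\mathsf S(\zeta)[p]/(\zeta-\psi)$; see \cite{G2}.

\emph{Step 2: the graph sum.} Let $W=\sum(\ell_j\log\ell_j-\ell_j)-y\log Q$. Its critical points $y_\alpha$ are the two roots of $\ell_1\ell_2=Q\ell_3\ell_4$. Let $\Gamma^*(x)=\exp\sum_{j\geq1}\frac{B_{2j}x^{1-2j}}{2j(2j-1)}$ be Stirling's series. For $f$ in the span of $1,y$, form the formal Laplace expansion at $y_\alpha$
$$
I_\alpha[f](\psi)=\frac1{\sqrt{-2\pi\psi}}\int f\,e^{(W-W(y_\alpha))/\psi}\prod_j\ell_j^{-1/2}\,\Gamma^*(\ell_j/\psi)\,dy .
$$
The shift $y\to y+\psi$ shows that $\mathcal I=e^{W(y_\alpha)/\psi}I_\alpha$ satisfies the quantum differential equation
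\begin{equation}\label{qde}
-\psi Q\partial_Q\,\mathcal I[f]=\mathcal I[y*f].
\end{equation}
As $Q\to0$ we have $\ell_\alpha(y_\alpha)\to0$. Expand the other factors in $\ell_\alpha$ and use $\frac1{2\pi i}\int\Gamma(x+n)c^{-x}dx=c^ne^{-c}$. This shows that $I_\alpha[f]$ is regular at $Q=0$, with value $f\prod_{j\ne\alpha}\ell_j^{-1/2}\Gamma^*(\ell_j/\psi)$ at $\ell_\alpha=0$.

These two properties characterize the inverse of Givental's $R$-matrix. By \cite{G2,Zo}, in the form given in \cite{PPZ}, the ancestor classes of $Y$ are therefore sums over stable graphs with vertices labelled by the $y_\alpha$:
\begin{itemize}
\item a marking with class $f$ carries $I_\alpha[f](\psi)$;
\item an edge carries $\big(\delta_{\alpha\beta}-\sum_iI_\alpha[f_i](\psi)I_\beta[f^i](\psi')\big)/(\psi+\psi')$, for dual bases $f_i,f^i$;
\item a vertex of genus $h$ and valence $m$ carries $c^{2-2h-m}$, with $c=I_\alpha[1](0)$, and any number of extra points with $\psi-\psi I_\alpha[1](\psi)/c$.
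\end{itemize}
By the dilaton equation, $c$ may be replaced by a nearby value. The factor $\mathbb C^2$ contributes $\Lambda(s_3)\Lambda(s_4)/(s_3s_4)$ at each vertex and $s_3s_4$ at each edge.

\emph{Step 3: away from $Q=1$.} Fix the genus and ancestor insertions of the form $y^i\psi^j$. The graph sum is rational and symmetric in the $y_\alpha$, so it is rational in $Q$. It is regular at $Q=0$. By the symmetry $(y,Q,b_1,b_2)\leftrightarrow(-y,1/Q,b_3,b_4)$, it is regular at $Q=\infty$.

In positive degree the spaces of maps to $Y$ are compact, of constant virtual dimension. So $s_3s_4$ times the coefficient of $Q^d$ is a homogeneous polynomial in the weights, of degree independent of $d>0$. The poles in $Q$ are therefore independent of the weights. For fixed $Q\ne0,1,\infty$ and generic weights the graph sum is regular. Hence the only possible pole is $Q=1$.

\emph{Step 4: at $Q=1$.} Put $Q=e^t$. One critical point stays finite and nondegenerate, and its $I_\alpha$ is regular in $t$. The other is $y_\infty\sim\kappa/t$. For large $y$ the integrand is a constant times
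$$
f\,y^{\kappa/\psi-2}e^{-ty/\psi}\sum_{n\geq0}A_n(\psi)y^{-n},
$$
where $A_0=1$ and $A_n$ is a Laurent polynomial of degree at most $n$. After rescaling $y$ by $t$ we may integrate term by term. We get $I_\infty=(-\kappa)^{-1/2}\,\Gamma^*(\kappa/\psi)\,J$, with
$$
J[y^i]=e^{\varphi(t)/\psi}\sum_{n\ge0}\frac{A_n(\psi)\,t^{n+1-i}}{\prod_{j=1}^{n+1-i}(\kappa-j\psi)}\qquad(i=0,1),
$$
where $\varphi(t)=O(t)$ is a power series. By Mumford's formula, $\Gamma^*(\kappa/\psi)$ is the inverse $R$-matrix of $\Lambda(\kappa)/\kappa^h$. So we may drop this factor from $I_\infty$ and put $\Lambda(\kappa)/\kappa^h$ at each vertex labelled $\infty$. These vertices now carry the class of Section \ref{triple}.

Let $\cM$ be the space of sums $\sum_{j\ge0}t^jg_j(t)\phi_j$, with power series $g_j$, and let $\cM^+$ be the subspace $g_0=0$. Consider the coefficient of $t^n$ in $J[1]$, $J[y]$ or $\psi J[1]$. It is rational in $\psi$ and bounded at infinity. It is regular at $\psi=0$, because $J$ is a power series in $\psi$, and its other poles are simple and lie at $\kappa/j$ with $j\le n$. So all three series lie in $\cM$. Letting $\psi\to\infty$ in \eqref{qde} gives $J[y]\to1$ and $\psi J[1]\to-t$. Normalizing the vertex by $t/\kappa$, its extra points therefore carry
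\begin{equation}\label{back}
\psi-\frac\kappa t\,\psi J[1]=\mathbf t_*+\sum_{j\ge1}\theta_j\phi_j,\qquad\theta_j=O(t^{\max(1,j-1)}).
\end{equation}

We claim that every half-edge and every leg at such a vertex carries an element of $\cM^+$. Note that $(F(\psi)-F(\zeta))/(\psi-\zeta)\in\cM^+$ for $F\in\cM$.
\begin{itemize}
\item The numerator of an edge vanishes at $\psi=-\psi'$, which proves the claim at each end. If both ends are labelled $\infty$, taking double residues shows that the coefficient of $\phi_j(\psi)\phi_{j'}(\psi')$ is $O(t^{j+j'})$.
\item A leg carries $F(\psi)/(\zeta-\psi)$, with $F=J[\mathsf S(\zeta)[p]]$ and $\zeta=\omega/n$. The vector $\Sigma=Q^{y(p)/\zeta}\mathsf S(\zeta)[p]$ satisfies $\zeta Q\partial_Q\Sigma=y*\Sigma$. By \eqref{qde}, $e^{W(y_\infty)/\zeta}J[\Sigma](\zeta)$ is independent of $t$. But it is $t^{-\kappa/\zeta}$ times a power series in $t$, and $\kappa/\zeta$ is not an integer. So $F(\zeta)=0$.
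\end{itemize}

Expand the vertex in the $\theta_j$. A term $\partial_{j_1}\cdots\partial_{j_m}\cF_h(\mathbf t_*)$, where $m$ counts half-edges, legs and $\theta$'s, comes with a power of $t$ at least $\sum j_i-(2h-2+m)$. By Lemma \ref{local}, every nonzero term with $m\ge1$ is regular at $t=0$. So a series with legs has no pole at $Q=1$. With Steps 1 and 3, this proves the first statement.

Without insertions and for $h\ge2$, the only singular term is
$$
(-\kappa^2/t^2)^{h-1}\cF_h(\mathbf t_*)=(2h-3)!\,\beta_h\,t^{2-2h}.
$$
This is the polar part of $\beta_h\sum_{n\geq1}n^{2h-3}Q^n$, so by Step 3 the two series agree in positive degrees. In genus zero the degree $n$ invariant of $Y$ is $1/n^3$, and in genus one it is $1/(12n)$ \cite{FP}. The coefficient of $y\otimes y$ in the diagonal of $Y$ is $-\kappa$, so the boundary expression for $c_1(\mathbb E)$ in genus one gives $\int c_1(\mathbb E)=-\kappa/(24n)$. Since $\beta_0=\frac1{s_3s_4}$ and $\beta_1=\frac1{12}-\frac{\kappa^2}{24s_3s_4}$, the second statement holds for $h\le1$ too.
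\end{proof}

\section{The Bethe Equations}\label{betheeq}

In this section $q_2,q_3,q_4$ are independent variables, $q_1=1/(qq_2)$, and $\mathbb K=\overline{\mathbb Q(q_3,q_4)}$. A box $a=(i,j)$ of a partition, with $i,j\ge0$, has weight $\chi_a=q_3^iq_4^j$. Put $V_\nu=\sum_{a\in\nu}\chi_a$ and
$$
m_\nu=\prod_{a\in\nu}\frac1{[q_3^{\mathrm{arm}(a)+1}q_4^{-\mathrm{leg}(a)}]\,[q_3^{-\mathrm{arm}(a)}q_4^{\mathrm{leg}(a)+1}]},
$$
with arms measured in the direction of $i$.

\subsection{The Solutions}
For the additive analogue of the next lemma, compare \cite{Schi}.

\begin{lemma}\label{exist}
For each partition $\nu$ there is a regular solution $X^\nu$ over $\mathbb K[[q_2]]$, indexed by the boxes of $\nu$, with $H\ne0$. Modulo $q_2$ it satisfies $X_a\equiv\chi_a$ and $M_2/M_0\equiv m_\nu$.
\end{lemma}

\begin{proof}
Order boxes componentwise, and let $n_a$ be the number of boxes $b\ge a$ of $\nu$. Substitute
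$$
X_a=\chi_a\exp\sum_{b\le a}y_b,\qquad y_a=q_2^{n_a}\eta_a,
$$
with units $\eta_a$. Put $n_a=0$ and $\eta_a=1$ outside $\nu$. A factor of $P_a$ that vanishes at $X=\chi$ is either $X_{(0,0)}-1$, or involves two boxes $b'<b$ and is $y_b$ times a unit. Since $n_a+n_{a+(1,1)}-n_{a+(1,0)}-n_{a+(0,1)}=1$, we get
$$
P_a=C_a\,\frac{\eta_{a+(1,0)}\,\eta_{a+(0,1)}}{\eta_a\,\eta_{a+(1,1)}}\,(1+O(q_2)),\qquad C_a\in\mathbb K^*.
$$
The exponent matrix is triangular with diagonal $-1$. So Hensel's lemma gives a solution. It is regular, and $H=(1+O(q_2))\prod y_a^{-1}$. Finally,
$$
\frac{M_2}{M_0}=\frac{(-1)^d}H\,\frac{\Pi'\,\Pi(q)}{\Pi(q_3)\Pi(q_4)\prod[X_a^{-1}][qX_a]}.
$$
The vanishing brackets contribute $\prod(-y_a)^{-1}$ to leading order. The others give the inverse product over the weights of $V_\nu^*+qV_\nu-(1-q_3)(1-q_4)V_\nu V_\nu^*$. This is the tangent character of the Hilbert scheme, so they give $m_\nu$.
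\end{proof}

Call a polynomial $\cQ$ with $\cQ(0)=1$ \emph{extendable} if there are polynomials $\cQ_0=\cQ,\cQ_1,\cQ_2,\dots$ with
\begin{equation}\label{ext}
\cQ_n(qx)\cQ(x)-q_1^{-n}\cQ_n(x)\cQ(qx)=(1-q_1^{-n})(1-x)\,\cQ_{n-1}(q_3x)\,\cQ(q_4x),
\end{equation}
and a second such sequence with $q_3$ and $q_4$ exchanged.

\begin{lemma}\label{classify}
Over any field containing $\mathbb Q(q_2,q_3,q_4)$, a polynomial $\cQ=\prod(1-xX_a)$ with all $X_a\ne0$ is extendable if and only if $X$ is a regular solution. The regular solutions are algebraic over $\mathbb Q(q_2,q_3,q_4)$, and they are exactly the $X^\nu$.
\end{lemma}

\begin{proof}
Let $X$ be a regular solution and suppose $\cQ_{n-1}$ has been found. For a root $r$ of $\cQ$, the values of \eqref{ext} at $x=r$ and $x=r/q$ each prescribe $\cQ_n(r)$. The previous equation at $x=r/q_4$ gives
$$
\cQ_{n-1}(q_3r)\cQ(r/q_4)=q_1^{1-n}\cQ_{n-1}(r/q_4)\cQ(q_3r),
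$$
which is trivially true for $n=1$. By this and \eqref{bethe}, the two prescriptions agree. Now divide \eqref{ext} by $\cQ(x)\cQ(qx)$. The polar parts match, and the polynomial part of $\cQ_n/\cQ$ can be solved for because $q^j\ne q_1^{-n}$. So $\cQ$ is extendable.

It remains to show that, over $\overline{\mathbb K((q_2))}$, there are at most $p(d)$ extendable polynomials of degree $d$. Modulo the maximal ideal, $q_1^{-n}=0$ and \eqref{ext} telescopes to
\begin{equation}\label{div}
\cQ_n(q_3q_4^nx)\,\cQ(x)=\cQ(q_3x)\,\cQ(q_4^nx)\prod_{j=0}^{n-1}(1-q_4^jx).
\end{equation}
Suppose some $X_a$ is not a unit. Replace $x$ by $x/X_a$, make each polynomial primitive, and reduce. Then \eqref{div} holds with the last product replaced by a monomial. For large $n$, it says that the nonempty finite set of nonzero roots of the reduction of $\cQ$ is stable under $q_3$. This is impossible.

So the $X_a$ are units. For large $n$, \eqref{div} shows that the multiset $\Sigma$ of their reductions lies in the multiset union of $q_3\Sigma$ and $\{q_4^j:j\ge0\}$. Together with the symmetric condition, this says that $\Sigma$ is the set of weights of a partition.

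Suppose that two distinct extendable polynomials have the same reduction $\bar\cQ$. Write their difference as a scalar times a primitive polynomial $\delta$. By \eqref{ext}, the coefficients of $\cQ_n$ are integral polynomials in those of $\cQ$. Hence $\bar\cQ+\varepsilon\bar\delta$ satisfies \eqref{div} over $\mathbb K[\varepsilon]/(\varepsilon^2)$. For large $n$, exactly one factor on the right vanishes at each root of $\bar\cQ$, and it does so simply. So the weights of the boxes $(0,j)$ do not move, and then, by induction on $i$, neither do the others. Thus $\bar\delta=0$, a contradiction.
\end{proof}

\subsection{Moments}
Let $Z(Q)$ be a power series with constant term $1$. Give a weight $w(X)$ to each regular solution, of every size $d(X)$, with $w(\varnothing)=1$. We say that $w$ is \emph{of type $Z$} if, for every symmetric function $f$,
$$
Z(Q)^{-1}\sum_XQ^{d(X)}w(X)f(X)\quad\text{is a polynomial of degree at most }\deg f.
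$$
For $\{j,k,l\}=\{2,3,4\}$ put $Z^{(j)}=\exp\sum_{n\ge1}Q^n/(n[q_k^n][q_l^n])$.

\begin{lemma}\label{unique}
There is at most one $w$ of a given type. If $w$ has type $Z^{(2)}$, its values are algebraic over $\mathbb Q(q_2,q_3,q_4)$, and $w(X^\nu)\in m_\nu+q_2\mathbb K[[q_2]]$.
\end{lemma}

\begin{proof}
Let $\tilde H_\nu$ be the modified Macdonald polynomials with parameters $q_3,q_4$. Put $\mathsf m=(1-q_3)(1-q_4)$ and $\nabla\tilde H_\nu=\prod_a(-\chi_a)\,\tilde H_\nu$. In plethystic notation, the identity of \cite{GHT} and the Cauchy formula read
\begin{gather*}
\Exp[(1/\mathsf m-V_\nu)A]=\nabla\big(\Exp[-A/\mathsf m]\,\tilde H_\nu[A+1]\big),\\
\sum_\nu Q^{|\nu|}m_\nu\tilde H_\nu[A]=\Exp[q^{1/2}QA/\mathsf m].
\end{gather*}
Suppose $\sum_{\nu\vdash d}c_\nu f[V_\nu]=0$ whenever $\deg f<d$. By the first identity, $F=\sum c_\nu\tilde H_\nu$ satisfies $F[A+1]=F[A]$. Being homogeneous of positive degree, $F$ is zero.

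So the matrix $\big(f(X^\nu)\big)$, with $\deg f<d$ and $\nu\vdash d$, has rank $p(d)$, even modulo $q_2$. The type condition at $Q^d$ therefore determines the weights of size $d$ from the smaller ones by linear algebra. Combining the two identities gives
$$
\sum_\nu Q^{|\nu|}m_\nu\Exp[(1/\mathsf m-V_\nu)A]=Z^{(2)}\,\nabla\Exp[(q^{1/2}Q-1)A/\mathsf m].
$$
Hence the $m_\nu$ solve the equations of type $Z^{(2)}$ modulo $q_2$.
\end{proof}

Write $P_a=q_2N_a/D_a$, with the numerator and denominator displayed in \eqref{bethe}. Let $I_d$ be the ideal of symmetric Laurent polynomials that vanish when three variables equal $(x,q_3x,qx)$ or $(x,q_4x,qx)$, and when two variables equal $(1,q_5)$. For $G\in I_{d-1}$ and $n\in\mathbb Z$ put
$$
\mathcal D(G,n)=\sum_a\frac{X_a^n\,G(X_1,\dots,\widehat{X_a},\dots,X_d)\,D_a}{\prod_{b\ne a}(X_a-X_b)},
$$
and define $\mathcal N(G,n)$ in the same way with $N_a$.

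\begin{fact}[{\cite[Section 3]{FJMM}}]\label{wheel}
These elements lie in $I_d$, and the $\mathcal D(G,n)$ span a subspace of codimension $p(d)$.
\end{fact}

\begin{prop}\label{residue}
For $j=3,4$, the weights $M_j/M_0$ are of type $Z^{(j)}$.
\end{prop}

\begin{proof}
By symmetry take $j=3$.

\emph{Step 1: a deformation.} Let $q_5$ be independent of $q=q_3q_4$, and take generic $|q_3|,|q_4|,|q_5|<1$. Put
$$
\Omega=\frac{\Pi'}{\Pi(q_3)\Pi(q_4)}\prod_a\frac{dX_a}{X_a(1-X_a)(qX_a-1)}.
$$
For a Laurent polynomial $G$, let $d!\,\cL_d(G)$ be the sum over $(\mathbb C^*)^d$ of the Grothendieck residues of $G\Omega/\prod(1-P_a)$, with respect to the equations $D_a-q_2N_a$.

If a group of variables tends to $0$ or to $\infty$, then $N_a/D_a$ stays bounded for the largest variable of the group. So for small $q_2$ the common zeros in $(\mathbb C^*)^d$ lie near those of the $D_a$, which are finitely many and lie in the closed unit polydisc. Thus $\cL_d(G)$ is a rational function of the parameters, and
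$$
d!\,\cL_d(G)=\sum_{m\in\mathbb Z_{\ge0}^d}q_2^{|m|}\cL_m(G),
$$
where $\cL_m(G)$ is the sum over $(\mathbb C^*)^d$ of the residues of $G\Omega\prod(N_a/D_a)^{m_a}$.

Integrate this last form over the torus $|X_a|=R$, with $1<R<1/|q|$. The result is the sum of all its residues in the polydisc, including those where some variables vanish. Thus
\begin{equation}\label{global}
\oint_{|X_a|=R}\ =\ \sum_{A\subset\{1,\dots,d\}}\ \operatorname*{Res}_{X_a\ne0,\ a\in A}\ \oint_{|X_b|=r,\ b\notin A}\qquad(r\text{ small}).
\end{equation}

\emph{Step 2: regularity.} If $m_a=m_b$, the factor of the form that involves both $X_a$ and $X_b$ does not contain $q_5$. If $m_a>m_b$, its only poles are at $X_a=q_iX_b$. If $m_a>0$, there is no pole at $X_a=1/q$. So in each torus integral in \eqref{global} we may separate the radii as far as we like, with larger $m_a$ on larger circles. These integrals are therefore holomorphic for all $q_5\ne0$.

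The inner integrals yield Laurent polynomials in the remaining variables, times the form for $m|_A$. By induction on $d$, each $\cL_m(G)$ is regular at $q_5=1/q$. Hence the rational function $\cL_d(G)$ is regular at the generic point of that divisor.

\emph{Step 3: the moments.} Take $G_f=q_2^{d/2}f\,\Pi(q_3)\prod(qX_a-1)$, with $\deg f<d$. Letting $R\to\infty$ shows that the left side of \eqref{global} is zero. On the right let $r\to0$, separate the radii as above, and set $q_5=1/q$. The factors between variables of very different sizes tend to $1$. So a group of $n$ small variables with the same exponent $m$ contributes
$$
\frac{q_2^{n(m+1/2)}}{n!}\oint\frac{\Pi'}{\Pi(q_4)}\prod\frac{dX_a}{2\pi iX_a}=q_2^{n(m+1/2)}\,\frac{(-1)^nq_4^{n^2/2}}{(1-q_4)\cdots(1-q_4^n)},
$$
by the Cauchy identity. The generating series of all small groups is
$$
\prod_{m,l\ge0}\big(1-Qq_2^{m+1/2}q_4^{l+1/2}\big)=1/Z^{(3)}.
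$$
Hence $\sum_dQ^d\cL_d(G_f)/Z^{(3)}$ is a polynomial of degree at most $\deg f$.

\emph{Step 4: the support.} The functional $\cL_d$ kills $\mathcal D(G,n)-q_2\mathcal N(G,n)$ for generic $q_5$, and hence for $q_5=1/q$. Consider all linear maps $I_d\to\mathbb K[[q_2]]$ that kill these elements. Such a map is zero if it vanishes on a complement to the span of the $\mathcal D(G,n)$, as one sees from its lowest order term. By Fact \ref{wheel}, these maps form a module of rank at most $p(d)$. Evaluation at the $X^\nu$ gives $p(d)$ independent ones. Since $G_f\in q_2^{d/2}I_d$, there are weights $w$ with $\cL_d(G_f)=\sum_\nu w(X^\nu)f(X^\nu)$ for all $f$.

\emph{Step 5: the weights.} Since $H\ne0$, the solution $X^\nu$ deforms to a solution $X^*$ in power series of $q_5-1/q$. Write $D_a-q_2N_a=\sum_bA_{ab}(X)(X_b-X_b^*)$. The polynomial $\det A$ is a unit at $X^*$, and is zero in the local ring of every other solution. Let $f$ be its symmetrization. Then $\cL_d(G_f)$ is the simple residue at $X^*$. At $q_5=1/q$ this gives
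$$
w(X^\nu)=\frac1H\,\frac{\Pi'}{\Pi(q_4)}\prod_a\frac{q_2^{1/2}}{1-X_a}=\frac{M_3}{M_0}.\qedhere
$$
\end{proof}

\section{Computing the Theory}\label{compute}

\subsection{The Baxter Polynomial}
Assume $\sum s_i=0$, so that $\kappa=s_1+s_2$. In $\cT$ set
\begin{equation}\label{times}
a_{-n/s_1}=\frac{(-1)^n\kappa}n\binom{n\kappa/s_1-1}{n-1}\,\sG(n/s_1)\in\cA_d\qquad(n\ge1),
\end{equation}
and all other $a_\xi=0$. Define
$$
\cQ(x)=\cT(x)\big/Z^{(2)}(q^{-1/2}x)\in\cA_d[[x]].
$$

\begin{prop}\label{baxter}
The series $\cQ(x)$ is a polynomial of degree at most $d$. More generally, if $n=\sum j_i$, then
$$
x^{ns_1/\kappa}\,Z^{(2)}(q^{-1/2}x)^{-1}\prod_i\frac{\partial}{\partial a_{j_i/\kappa}}\,\cT(x)
$$
is a polynomial of degree at most $d+n$.
\end{prop}

\begin{proof}
Let the $s_i$ be independent for the moment. Rotate the level zero cap, relative at $\infty$, with tangent weight $z=-\sum s_i$ at $0$. At $0$ attach a $(-1,-1)$-curve $E$ with tangent weight $s_1$ and normal weights $z,s_2$. The five weights at the far fixed point of $E$ are
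$$
-s_1,\quad s_1+z,\quad s_1+s_2,\quad s_3,\quad s_4 .
$$
Form the virtual localization graph sum \cite{GP} of this configuration, with degree $d$ on the cap and with $q^{-1/2}x$ recording the degree on $E$. At the far point add legs of degrees $j_i$ for the normal weight $s_1+s_2$. We evaluate this sum in two ways.

First fix the edges that cover the cap. They attach at $0$ as legs of the conifold for the normal weight $z$, of total degree $d$. By Proposition \ref{gap}, the sum is $Z^{(2)}(q^{-1/2}x)$ times a polynomial of degree at most $d+n$.

Now fix instead the edges that cover $E$. An edge of degree $m$ contributes
$$
u^2\,\frac{(q^{-1/2}x)^m}m\ \frac{\prod_{i=1}^{m-1}(z+is_1/m)(s_2+is_1/m)}{(-1)^m\,m!^2\,(s_1/m)^{2m}\,s_3s_4}.
$$
It inserts $\sigma\,\mathrm{ev}^*[0]/(s_1/m-\psi)$ in the cap. At the far vertex it inserts the product of the five weights, divided by $-s_1/m-\psi$. The cap invariants, the edges and the far vertex are all regular at $z=0$. There Mumford's relation gives $u^{2h-2}\Lambda(s_1)\Lambda(-s_1)/(-s_1^2)=(-v^2)^{h-1}$, so the far vertex is that of Section \ref{triple}. The factors attached to an edge multiply to \eqref{times}. Hence at $z=0$ the sum is, up to a nonzero constant, $x^{ns_1/\kappa}$ times the stated derivative of $\cT$.
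\end{proof}

The formula for $Z^{(2)}$ gives
$$
U(x)=(1-x)\frac{\cQ(q_3x)\cQ(q_4x)}{\cQ(x)\cQ(qx)}.
$$
By Proposition \ref{baxter}, the coefficient of $w^n$ in $\Phi$ is a multiple of $x^{-ns_1/\kappa}\cQ_n/\cQ$ for a polynomial $\cQ_n$. Normalizing $\cQ_n(0)=1$ turns \eqref{three} into \eqref{ext}. The same holds with $s_3$ and $s_4$ exchanged. By Lemma \ref{classify}, for each idempotent $\rho$,
\begin{equation}\label{roots}
\cQ_\rho(x)=\prod_a\big(1-xX_a(\rho)\big)
\end{equation}
for a regular solution $X(\rho)$ of size at most $d$. The coefficients of $\cQ_\rho$ are Laurent series in $u$ over $\mathbb Q[s_i^{\pm1},\kappa^{-1},\sqrt\sigma]$. This gives meaning to the specialization in Theorem \ref{desc}.

\subsection{Proof of Theorem \ref{desc}}\label{proofdesc}
Only \eqref{walk} remains. Fix positive integers $\kappa,s_3$, and let $s_1$ tend to an integer $m$ with $0<m<\kappa$. By Proposition \ref{baxter}, $\partial_{a_1}\log\cT$ is $x^{-s_1}/\cQ$ times a polynomial. Its only term that is singular at $s_1=m$ is the unstable one,
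$$
-\frac{a_{-m/s_1}\,(q^{-1/2}x)^{m-s_1}}{v^2\kappa s_3s_4\,(1-m/s_1)}.
$$
In \eqref{resL} this term is multiplied by $1-q_4^{m-s_1}$. Passing to the limit and using \eqref{times}, we obtain
$$
\res L^n=(-1)^{s_2}\frac{n!}{s_1!\,s_2!\,s_3!}\,\sG_\rho(1)+R(x)-R(q_4x)
$$
with a rational function $R$. This proves \eqref{walk}. It also shows that the constant term in \eqref{walk} may equally be taken at $x=\infty$. \qed

\subsection{Proof of Theorem \ref{main}}
Put $m^{ij}_\rho=\mu_{i,\rho}\mu_{j,\rho}/\lambda_\rho$. This is the contribution of $\rho$ to the sphere with $k_i=k_j=-1$ and the other levels zero.

\emph{Step 1: moments.} By \eqref{times} and \eqref{roots}, a symmetric function $f$ of $X(\rho)$ is a combination of products $\prod\sG_\rho(n_i/s_1)$ with $\sum n_i\le\deg f$. The coefficients depend on neither $d$ nor $\rho$. On the sphere with $k_1=k_j=-1$, these insertions are legs for the normal weight $s_1$, in the limit of trivial action on $\mathbb P^1$. So Proposition \ref{gap} gives, for $j=2,3,4$,
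\begin{equation}\label{mom}
\sum_dQ^d\sum_\rho m^{1j}_\rho f(X(\rho))=Z^{(j)}\cdot(\text{a polynomial of degree at most }\deg f).
\end{equation}

\emph{Step 2: the bijection.} We show by induction on $d$ that $\rho\mapsto X(\rho)$ is a bijection onto the regular solutions of size $d$, and that $m^{1j}=M_j/M_0$ for $j=3,4$. By \eqref{order} and \eqref{times}, and since $\cQ_\varnothing=1$,
$$
\sum_aX_a(\rho)=-d\,s_2/s_1+O(u).
$$
By induction, a regular solution of size $d'<d$ satisfies this with $d'$ in place of $d$. So $X(\rho)$ has size $d$.

Compare \eqref{mom} with Proposition \ref{residue} at the coefficient of $Q^d$. By the proof of Lemma \ref{unique}, the sum of $m^{1j}_\rho$ over all $\rho$ with $X(\rho)=X$ equals $(M_j/M_0)(X)$. This is nonzero, so the map is onto. Both sets have $p(d)$ elements, so it is bijective.

\emph{Step 3: exchanging $1$ and $2$.} The map $X_a\mapsto X_a'=1/(qX_a)$ carries regular solutions to regular solutions of the system with $q_1$ and $q_2$ exchanged. It inverts each $P_a$ and preserves $H$. So Step 2, with the indices exchanged, attaches to $\rho$ the solution $X(\bar\rho)'$ for some idempotent $\bar\rho$.

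We claim that $\bar\rho=\rho$. Let $U',L'$ be formed from $X'$ with the indices exchanged. Then $U(1/x)=-U'(x)/x$. So the anti-automorphism $x\mapsto1/x$, $S\mapsto S$ carries $L$ to $L'$, up to conjugation by $S^{s_3}$ and the sign of the second term. That term occurs $s_1+s_2$ times in $\res L^n$. By the last sentence of Section \ref{proofdesc}, formula \eqref{walk} gives $\sG_\rho=\sG_{\bar\rho}$. Hence $\cQ_\rho=\cQ_{\bar\rho}$, and $\bar\rho=\rho$.

Using $\prod_aP_a=1$, we conclude that
$$
\frac{\mu_2}{\mu_1}=\frac{m^{23}}{m^{13}}=\prod_a\frac{q_1^{1/2}(1-X_a)}{q_2^{1/2}(1-X_a')}=M_2 .
$$

\emph{Step 4: the last ratio.} By Steps 2 and 3,
$$
r:=\frac{\mu_3}{\mu_1M_3}=\frac{\mu_4}{\mu_1M_4}=\frac{\lambda}{\mu_1^2M_0}=\frac{M_2/M_0}{m^{12}}.
$$
We must show that $r=1$. Use $q_2,q_3,q_4$ as coordinates. Comparing mixed partial derivatives shows that
$$
\sum_a\log P_a\,d\log X_a+\sum_{j=2}^4\log M_j\,d\log q_j
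$$
is closed. So $\sum_j\log M_j\,d\log q_j$ is closed along each solution. By Lemma \ref{level}, so is $\sum_j\log(\mu_j/\mu_1)\,d\log q_j$. Their difference is $\log r\;d\log q$, so $\partial r/\partial q_2=0$.

By \eqref{mom}, $m^{12}$ has type $Z^{(2)}$. By Lemmas \ref{exist} and \ref{unique}, $r$ is algebraic and has an expansion in $1+q_2\mathbb K[[q_2]]$. Hence $r=1$. The formula for $Z_d(g|k)$ is now the structure formula $\sum_\rho\lambda_\rho^{g-1}\prod_i\mu_{i,\rho}^{-k_i}$ of a semisimple weighted TQFT. \qed

\section{Specializations of the Theory}\label{special}

\subsection{Admissible Covers}
Keep $s_1$, $s_2$ and $\bar u^2=u^2s_3s_4$ fixed, and let $s_3\to\infty$ with $\sum s_i=0$. In genus $h$, the bundles $L_3$ and $L_4$ contribute
$$
s_3^{h-1-dk_3}\,s_4^{h-1-dk_4}\,(1+O(1/s_3)).
$$
So $s_3^{dk_3}s_4^{dk_4}Z_d(g|k)_{\underline\eta}$ tends, coefficientwise, to the rank two series of \cite{BP} in the variable $\bar u$. If $s_1+s_2=0$ and $k_3=k_4=0$, Mumford's relation makes the limit unnecessary.

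By \cite{C}, the theory $\mathcal U$ agrees with that of \cite{BP} in level $(0,0)$, and its Calabi--Yau caps differ by the factor $(2\sin(\bar u/2))^d$. Take $k_3=2g-2-k_1-k_2$ and $k_4=0$. The admissible cover invariants, for arbitrary $s_1$ and $s_2$, are then
$$
A_d(g|k_1,k_2)=\bar u^{\,d(2-2g)}\Big(\frac{\bar u}{2\sin(\bar u/2)}\Big)^{d(k_1+k_2)}\lim_{s_3\to\infty}s_3^{dk_3}\sum_XM_0^{g-1}M_2^{-k_2}M_3^{-k_3}.
$$

\subsection{Degree One}
For $d=1$ we have $X=-q^{-1/2}[q_2]/[q_1]$ and $M_j=[q_j]/[q_1]$. At the Calabi--Yau level, Theorem \ref{main} gives
$$
Z_1(g|k)=\prod_{i=1}^4[q_i]^{g-1-k_i},
$$
the formula predicted in \cite{GPS}. At $s=(1,1,1,-3)$, Theorem \ref{desc} gives
$$
\sG_\varnothing(1)=\cosh\frac u2,\qquad\sG_\rho(1)=\cosh\frac u2\,\Big(1-4\sinh\frac u2\,\sinh\frac{3u}2\Big).
$$
The coefficients of $u^2$ are $\frac18$ and $\frac18-3$, as \eqref{order} requires.

\begin{thebibliography}{FJMM}
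\bibitem[AO]{AO} M. Aganagic, A. Okounkov, Quasimap counts and Bethe eigenfunctions, Mosc. Math. J. 17 (2017).
\bibitem[BP]{BP} J. Bryan, R. Pandharipande, The local Gromov--Witten theory of curves, J. Amer. Math. Soc. 21 (2008).
\bibitem[BS]{BS} A. Brini, Y. Schuler, Refined Gromov--Witten invariants, arXiv:2410.00118.
\bibitem[C]{C} R. Cavalieri, A TQFT of intersection numbers on moduli spaces of admissible covers, arXiv:math/0512225.
\bibitem[FJMM]{FJMM} B. Feigin, M. Jimbo, T. Miwa, E. Mukhin, Quantum toroidal $\mathfrak{gl}_1$ and Bethe ansatz, J. Phys. A 48 (2015), arXiv:1502.07194.
\bibitem[FP]{FP} C. Faber, R. Pandharipande, Hodge integrals and Gromov--Witten theory, Invent. Math. 139 (2000).
\bibitem[G1]{G1} A. Givental, Elliptic Gromov--Witten invariants and the generalized mirror conjecture, in Integrable Systems and Algebraic Geometry, World Scientific, 1998.
\bibitem[G2]{G2} A. Givental, Gromov--Witten invariants and quantization of quadratic Hamiltonians, Mosc. Math. J. 1 (2001).
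\bibitem[GHT]{GHT} A. Garsia, M. Haiman, G. Tesler, Explicit plethystic formulas for Macdonald $q,t$-Kostka coefficients, S\'em. Lothar. Combin. 42 (1999).
\bibitem[GP]{GP} T. Graber, R. Pandharipande, Localization of virtual classes, Invent. Math. 135 (1999).
\bibitem[GPS]{GPS} A. Giacchetto, R. Pandharipande, Y. Schuler, Membranes and maps, arXiv:2609.02409.
\bibitem[HK]{HK} M.-x. Huang, A. Klemm, Direct integration for general $\Omega$ backgrounds, Adv. Theor. Math. Phys. 16 (2012).
\bibitem[HS]{HS} D. Holmes, Y. Schuler, Experiments with membranes, maps and sheaves, arXiv:2609.03152.
\bibitem[KLWZ]{KLWZ} I. Krichever, O. Lipan, P. Wiegmann, A. Zabrodin, Quantum integrable models and discrete classical Hirota equations, Comm. Math. Phys. 188 (1997).
\bibitem[Li]{Li} J. Li, A degeneration formula of GW-invariants, J. Differential Geom. 60 (2002).
\bibitem[LLZ]{LLZ} C.-C. M. Liu, K. Liu, J. Zhou, A proof of a conjecture of Mari\~no--Vafa on Hodge integrals, J. Differential Geom. 65 (2003).
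\bibitem[LYZZ]{LYZZ} S.-Q. Liu, D. Yang, Y. Zhang, C. Zhou, The Hodge--FVH correspondence, J. Reine Angew. Math. 775 (2021).
\bibitem[Mo]{Mo} S. Monavari, The refined local Donaldson--Thomas theory of curves, arXiv:2506.14359.
\bibitem[NS]{NS} N. Nekrasov, S. Shatashvili, Bethe/gauge correspondence on curved spaces, JHEP 01 (2015).
\bibitem[OP]{OP} A. Okounkov, R. Pandharipande, Hodge integrals and invariants of the unknot, Geom. Topol. 8 (2004).
\bibitem[OS]{OS} A. Orlov, D. Scherbin, Hypergeometric solutions of soliton equations, Theoret. and Math. Phys. 128 (2001).
\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine, Relations on $\overline M_{g,n}$ via 3-spin structures, J. Amer. Math. Soc. 28 (2015).
\bibitem[Schi]{Schi} M. Schimpf, Stable pairs on local curves and Bethe roots, arXiv:2409.09508.
\bibitem[Schu]{Schu} Y. Schuler, Gromov--Witten invariants and membrane indices of fivefolds via the topological vertex, arXiv:2603.24256.
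\bibitem[Ta]{Ta} K. Takasaki, Cubic Hodge integrals and integrable hierarchies of Volterra type, arXiv:1909.13095.
\bibitem[UT]{UT} K. Ueno, K. Takasaki, Toda lattice hierarchy, Adv. Stud. Pure Math. 4 (1984).
\bibitem[Zo]{Zo} Z. Zong, Equivariant Gromov--Witten theory of GKM orbifolds, arXiv:1604.07270.
\end{thebibliography}
\end{document}
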